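\documentclass{amsart}
\usepackage{amssymb}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\ft{\mathfrak t}
\newcommand\cH{\mathcal H}
\newcommand\cD{\mathcal D}
\newcommand\bp{\mathbf p}
\newcommand\bH{\mathbf H}
\newcommand\sq{\mathsf q}
\newcommand\oP{\overline\Phi}
\newcommand\oY{\overline Y}
\newcommand\Rat{\operatorname{Rat}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ad{\operatorname{ad}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}

\title[Harmonic forms on monopole moduli spaces]{Harmonic forms on monopole
moduli spaces for all simple groups:\ A limit operator approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the square integrable harmonic forms on the moduli spaces of
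Euclidean monopoles with maximal symmetry breaking, for every compact simple
gauge group and every charge. The answer is the one predicted by S-duality.
There is one bound state of magnetic charge $p\alpha^\vee$ and electric charge
$q\alpha$ for each positive root $\alpha$ and each pair of coprime integers
$p>0$ and $q$, and there are no others. In particular, the neutral bound states
reproduce the root system of the Langlands dual group, as conjectured by
Montonen and Olive. The Hodge--de Rham operators in question are in general not
Fredholm. We identify their limit operators after rescaling, and obtain from
them an index formula that determines the kernels inductively.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we determine the kernel of the Hodge Laplacian on the moduli
spaces of magnetic monopoles on $\RR^3$, for an arbitrary compact simple group
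$G$ broken to a maximal torus. The magnetic charge $\gamma$ is a sum of simple
coroots. An $L^2$ harmonic form on the centered moduli space represents a bound
state of the constituents, and it has an electric charge proportional to
$\gamma$. Our main result, Theorem~\ref{main}, states that \emph{such a form
exists precisely for the pairs of charges $(p\alpha^\vee,q\alpha)$, with
$\alpha$ a positive root and $\gcd(p,q)=1$, and that it is then unique up to a
scalar.} This is the prediction of electric--magnetic duality
\cite{MO,Sen,DFHK}.

Lauter and Nistor \cite{LN} showed how to obtain the essential spectrum of a
Hodge Laplacian on an open manifold inductively, from operators of the same kind
that live at infinity; see \cite{CNQ} for later developments. This decides
whether the operator is Fredholm, but says nothing about the kernel when it is
not. Monopole moduli spaces have the right inductive structure, because a
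monopole near infinity breaks into monopoles of smaller charge. They have become
a standard test for the non-Fredholm theory \cite{HHM,FKS,KR}. We keep the
induction of \cite{LN}, but we form the limit operators after a rescaling. They
are then flat Dirac operators, with coefficients in the kernels for smaller
charges. No compactification or pseudodifferential calculus is needed.

Most earlier work concerns $G=SU(2)$, where the statement is Sen's conjecture.
Segal and Selby \cite{SS} showed that the predicted forms are forced by
topology. Hitchin \cite{Hi} proved vanishing outside the middle degree and
settled charge two; see also \cite{HHM}. Fritzsch, Kottke, and Singer \cite{FKS}
treated the coprime case, and Kottke and Rochon \cite{KR} charge three, both
using a compactification announced in \cite{FKS}. Higher rank brings a new
difficulty: the bound states sit at the bottom of the continuous spectrum and
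need not be visible in cohomology. The first of them lives on the Taub--NUT
space, which is diffeomorphic to $\RR^4$ \cite{GL,LWY}. Gibbons \cite{Gi} wrote
down the form for the charge $(1,\dots,1)$ of $SU(N)$, where the metric is
explicit. We know of no earlier determination of the kernel for a charge that
involves several simple coroots and repeats one of them.

The paper is organized as follows. In Section~\ref{S1} we state the standard
facts that we use and attach to each monopole a configuration of points. The
estimates there are a uniform version of Taubes' cluster decomposition
\cite{Ta2}. Section~\ref{S2} recalls the rational map of a monopole and contains
the statement of the main theorem. In Section~\ref{S3} we prove that the
factorization of rational maps is almost an isometry when the clusters are far
apart, whatever their internal structure. The tool is the subharmonicity
argument of Donaldson \cite{Do} and Jarvis \cite{Ja}. Sharper asymptotics in
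particular regions were obtained for unitary groups by Bielawski
\cite{Bi1,Bi2}.

Section~\ref{S4} identifies the rescaled limit operators. It leads to a Hardy
inequality at infinity, of the kind studied by Carron \cite{Ca}. We only control
the metric in $C^0$, and for this reason we rely, as in \cite{Dod}, on the fact
that $d$ does not depend on the metric. In Section~\ref{S5} we add a Gaussian
weight and count the small eigenvalues, which gives an index formula. Counting
threshold states by confining them is an idea from physics \cite{PR}. In
Section~\ref{S6} we evaluate the formula by localization, and this is where the
roots appear.

\section{Monopoles and their positions}\label{S1}

We take $G$ with trivial center. Let $T$ be a maximal torus and $\ft$ the real
span of the coroots. Our conventions are Hermitian, so that Higgs fields are
conjugate to elements of $\ft$. The invariant form is normalized so that short
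coroots have square $2$. We put $\ell_\alpha=(\alpha^\vee,\alpha^\vee)/2$, so
that $(\alpha^\vee,\cdot)=\ell_\alpha\alpha$. Fix $\phi\in\ft$ on which all
simple roots are positive. A \emph{charge} is a non-empty sum $\gamma$ of simple
coroots, and $|\gamma|$ is the number of its terms. In the first three sections,
the constants $C,c>0$ depend only on $G$, $\phi$, and a bound for $|\gamma|$.

A \emph{monopole} is a non-trivial finite energy solution $(A,\Phi)$ of
$*F_A=\nabla\Phi$ on $\RR^3$ such that the dominant conjugate $\oP$ of $\Phi$
tends to $\phi$ at infinity. Then $\oP=\phi-\gamma/2|\cdot|+O(|\cdot|^{-2})$ for
a charge $\gamma$, and the energy is $2\pi(\phi,\gamma)$. Let $M_\gamma$ be the
moduli space of such monopoles, framed at the upper end of the vertical axis. We
take the following facts from the literature \cite{AH,Ta1,Ja,Me,MRV}.

\smallskip
(M1) $M_\gamma$ is a connected hyperk\"ahler manifold of dimension $4|\gamma|$.
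Its tangent vectors, or \emph{zero modes}, are the $L^2$ solutions of the Dirac
equation $\cD a=0$ that combines the linearized equation with the Coulomb gauge
condition. The metric is the $L^2$ metric, and the zero mode has the least norm
among the variations that represent it.

(M2) The translations, the group $Spin(3)$, and $T$ act isometrically. The
rotations rotate the K\"ahler forms, and $T$ changes the framing. Let $X_h$
denote the generator given by $h\in\ft$. The translations and $X_\phi$ span a
parallel quaternionic line. Thus $M_\gamma=\RR^3\times N_\gamma$ isometrically.
The first coordinate is the \emph{center} $y$, determined by
$(\phi,\oP)=|\phi|^2-(\phi,\gamma)/2|\cdot-y|+O(|\cdot|^{-3})$.
\smallskip

We write $\vartheta$ for the parallel one-form on $N_\gamma$ dual to $X_\phi$.
Let $\beta=|\phi|^2-|\Phi|^2$. The \emph{core} of a monopole is
$K=\{\beta\ge\epsilon_0\}$, for a small fixed $\epsilon_0$, and
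$r_K=1+\dist(\cdot,K)$. Outside $K$ the Higgs field is regular. It defines there
a $T$-bundle, and a splitting $a=a^\parallel+a^\perp$ into a Cartan part and its
complement.

\begin{lemma}\label{decay}
The core is covered by at most $C$ balls of radius $C$. Every zero mode, and in
particular $\nabla\Phi$, satisfies $|a^\perp|\le Ce^{-cr_K}\|a\|$ and
$|a|\le Cr_K^{-2}\|a\|$.
\end{lemma}

\begin{proof}
The largest eigenvalue of $\Phi$ in an irreducible representation is
subharmonic. Hence $\oP$ lies in the convex hull of the Weyl orbit of $\phi$, so
$|\oP-\phi|\le C\beta$. Since the energy is bounded and the dimension is three,
Uhlenbeck's theorem bounds $F_A$ and its derivatives. The derivatives of a zero
mode are then bounded by multiples of $\|a\|$. The function $\beta$ is the
Newton potential of $2|\nabla\Phi|^2$. So every point of $K$ is the center of a
ball of radius $C$ with energy at least $c$, which gives the covering. It also
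follows that $F_A$ is as small as we wish at distance $\ge1$ from $K$, if
$\epsilon_0$ is small.

In that region write $A=A_0+b$, where $A_0$ preserves the splitting and
$|b|\le C|(\nabla\Phi)^\perp|$. If $\cD_0$ is the Dirac operator of
$(A_0,\Phi)$, then $\cD_0a^\perp$ and $\cD_0a^\parallel$ are $O(|b||a|)$. The
Weitzenb\"ock formula gives $\|v\|\le C\|\cD_0v\|$ for compactly supported
$v=v^\perp$, because $\ad\Phi$ is uniformly invertible on such sections. Let
$\chi$ be a cutoff that vanishes near $K$, and let $W=\chi e^{c\min(r_K,k)}$.
For small $c$ we obtain, uniformly in $k$,
$$
 \|Wa^\perp\|\le C\|a\|+C\big\|W|b||a|\big\|.
$$
For $a=\nabla\Phi$ the last term is absorbed by the left hand side. Thus $b$
decays exponentially in $L^2$ and, by interpolation, pointwise with its
derivatives. The same follows for $a^\perp$, for any $a$. Finally,
$\chi a^\parallel$ solves a flat Dirac equation with right hand side
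$O(e^{-cr_K}\|a\|)$, and the fundamental solution is $O(|\cdot|^{-2})$.
\end{proof}

A \emph{configuration} of charge $\gamma$ is an unordered family $x$ of
$|\gamma|$ points $x_a\in\RR^3$, each carrying a simple coroot $\kappa_a$, with
$\sum\kappa_a=\gamma$. We use the Euclidean metric on configurations in which
$x_a$ has mass $2\pi(\phi,\kappa_a)$. Let $\oY$ be the cone of configurations
with barycenter $0$, and let $|x|$ be the norm of $x$ after recentering.

\begin{definition}
We call $x$ an \underline{$R$-position} of a monopole if $K$ lies within
distance $R$ of $x$ and if, outside this neighborhood, the Chern class of the
$T$-bundle on any closed surface is the total charge of the enclosed points.
\end{definition}

\begin{lemma}\label{position}
There is $R_0$ such that every monopole $m$ has an $R_0$-position $x=x(m)$. Two
$R$-positions of $m$, $R\ge1$, are at distance at most $CR$. Moreover:

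(i) At distance $\ge C$ from $x$ we have
$\oP=\phi-\sum_a\kappa_a/2|\cdot-x_a|+O(r_K^{-2})$, and this expansion may be
differentiated.

(ii) $\dist(x(m),x(m'))\le C(1+\dist(m,m'))$, and the barycenter of $x$ is
within $C$ of the center of $m$.

(iii) $\|X_h\|\le C|h|$, and the generators of the rotations about the center
have norm at most $C(1+|x|)$.
\end{lemma}

\begin{proof}
Suppose that the $k$th term of a sequence has no $k$-position. Along a
subsequence, the cores fall into groups of bounded diameter whose distances tend
to infinity. By Lemma~\ref{decay} and the potential formula, $\beta$ tends to
zero uniformly away from the cores. So the translates centered at one group
subconverge, up to gauge, to a monopole. Placing its charge at that group gives
a contradiction. Two $R$-positions have the same charge in each component of the
union of their $R$-neighborhoods, which bounds their distance.

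(i) Cover a neighborhood of $x$ by well separated balls of bounded radius. On
their complement, the curvature of the $T$-bundle is $*d\oP+O(e^{-cr_K})$. It
has the same periods as the curvature of the Dirac monopoles at $x$, so the
difference extends to a bounded closed form on $\RR^3$. The error term $e$ in
(i), suitably extended, therefore solves $\Delta e=\operatorname{div}W$ with
$W=O(e^{-cr_K})$. This proves (i).

(ii) Along a path of unit speed, $\Phi$ varies with bounded pointwise speed. By
(i), $x(m)$ remains a $C$-position for a time $c$. The assertion about the
center follows from (i) and (M2).

(iii) We represent $X_h$ by the covariant derivative of the Cartan section $h$,
cut off near $K$. A rotation field $v$ is represented by $\iota_vF_A$ and
$\nabla_v\Phi$, plus an infinitesimal gauge transformation. Outside the ball of
radius $C(1+|x|)$, the latter cancels the contribution of the Dirac monopole at
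the center, and by (i) what remains is $O((1+|x|)|\cdot|^{-2})$. Inside this
ball $|v|\le C(1+|x|)$.
\end{proof}

We choose $x(m)$ compatibly with $T$ and with translations. It then induces a
map $x:N_\gamma\to\oY$.

\section{Rational maps and geometric operators}\label{S2}

Write the points of $\RR^3$ as $(z,\tau)\in\CC\times\RR$, and put
$$
 \lambda(z,\tau)=\log\frac{\sqrt{|z|^2+\tau^2}+\tau}{2},\qquad
 \psi_x=-\phi\tau+\sum_a\frac{\kappa_a}{2}\lambda(\cdot-x_a).
$$
Note that $|\nabla\lambda|\le C/|z|$. The operators $\nabla_{\bar z}$ and
$\nabla_\tau+\Phi$ commute. A section along a vertical line is \emph{parallel}
if it is killed by the second one. The parallel sections of the complex adjoint
bundle that are bounded as $\tau\to+\infty$ form a Borel subalgebra, and so do
those bounded as $\tau\to-\infty$. We obtain holomorphic reductions to opposite
Borel subgroups $B^+$ and $B^-$ of $G_\CC$.

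The $T_\CC$-bundle associated with the first reduction has a unique holomorphic
parallel trivialization that is asymptotic, as $\tau\to+\infty$, to a unitary
frame times $e^{\psi_x}$, the unitary frame being the framing when $z=0$. This
reduces the structure group to the unipotent radical $U^+$. Where the two Borel
subalgebras are opposite, the $U^+$-bundle has a unique section $\sigma$ lying
in the $B^-$-reduction. In a suitable holomorphic trivialization, $\sigma$ is a
rational function $\nu$ with values in $U^+$ and $\nu(\infty)=1$. We regard
$\nu$ as a based map to $G_\CC/B^-$.

\smallskip
(M3) The map $m\mapsto\nu$ is a diffeomorphism from $M_\gamma$ onto the variety
$\Rat_\gamma$ of based rational maps of degree $\gamma$, and $T$ acts on $\nu$
by conjugation \cite{Do,Hu,Ja}.
\smallskip

The \emph{principal part} of $\nu$ at a pole is its germ modulo left
multiplication by holomorphic germs. It has a degree, which is a charge. The
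principal parts determine $\nu$ and can be prescribed independently. Separating
them into groups is a local isomorphism onto a product of spaces
$\Rat_{\gamma_j}$; this is the usual factorization property \cite{BDF}.

\begin{lemma}\label{lines}
Suppose that the vertical line over $z$ stays at distance $\ge r\ge C$ from $x$.
Then $z$ is not a pole, and on this line $\sigma=k(1+O(1/r))e^{\psi_x}$, with
$k$ a unitary frame. A variation by a zero mode $a$ satisfies there
$|\dot\sigma\sigma^{-1}|\le C\|a\|/r$. The projection of $x$ to $\CC$ is within
distance $C$ of the divisor of poles. The monopoles with position in a bounded
set form a relatively compact subset of $M_\gamma$.
\end{lemma}

\begin{proof}
In an $A_0$-parallel frame the equation is
$\partial_\tau\sigma=-(\oP+b_\tau)\sigma$. Here $\int|b|\le Ce^{-cr}$, and the
positive roots are $\ge c$ on $\oP$. By Levinson's theorem there is a solution
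$(1+O(\int|b|))\exp(-\int\oP)$. Lemma~\ref{position}(i) gives
$\int|\oP+\partial_\tau\psi_x|\,d\tau\le C/r$, whence the formula for $\sigma$.
The variation $u=\dot\sigma\sigma^{-1}$ is a bounded solution of
$(\nabla_\tau+\ad\Phi)u=-(a_\tau+a_\Phi)$ whose Cartan part vanishes at
$+\infty$. We integrate the positive root components from $-\infty$ and the
others from $+\infty$, and use Lemma~\ref{decay}.

Consider a disc such that the lines over its boundary are as above. Far up and
far down, the two Borel reductions trivialize the $T_\CC$-bundle holomorphically
over the disc. The ratio of these trivializations has the poles as its divisor.
The degree of the poles in the disc is thus the Chern class on the boundary of a
long cylinder, which is the charge of $x$ over the disc. We apply this to
disjoint discs of bounded radius covering the projection of $x$.

A sequence with bounded positions subconverges locally smoothly to a monopole of
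the same charge. Our estimates at infinity are uniform along the sequence, so
the reductions, and hence the rational maps, converge.
\end{proof}

In particular, $M_\gamma$ and $N_\gamma$ are complete. For generic $\nu$ there
are $|\gamma|$ poles $\zeta_a$. Each has as degree a simple coroot $\kappa_a$,
and the corresponding simple root coordinate of $\nu$ has a residue $e_a$. By
\cite{BDF}, the function
\begin{equation}\label{Q}
 Q=\prod_ae_a^{(\kappa_a,\kappa_a)/2}
   \prod_{a<b}(\zeta_a-\zeta_b)^{(\kappa_a,\kappa_b)},
\end{equation}
with the poles ordered by their degrees, extends to an invertible regular
function on $\Rat_\gamma$. For $SU(2)$ it is the resultant. The torus acts on
$Q$ through the character $(\gamma,\cdot)$, and $\Theta=\arg Q$ descends to
$N_\gamma$. For $t\in\RR$, we consider on $N_\gamma$ the operators
$$
 d_t=d+it\,d\Theta\wedge\,,\qquad D=d_t+d_t^*,
$$
and we let $\cH_\gamma=\cH_{\gamma,t}$ be the $L^2$ kernel of $D$. Its elements
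are the bound states of electric charge $t(\gamma,\cdot)$.

\begin{theorem}\label{main}
Suppose that $\gamma=p\alpha^\vee$ for a positive root $\alpha$, and that
$t\ell_\alpha=q/p$ for an integer $q$ prime to $p$. Then $\cH_{\gamma,t}$ has
dimension one in each of the degrees $2|\gamma|-2$ and $2|\gamma|-1$, and
vanishes in the other degrees. In all other cases $\cH_{\gamma,t}=0$.
\end{theorem}

The two forms differ by the factor $\vartheta$. Indeed,
$N_\gamma=(\RR\times M^0_\gamma)/\ZZ$, where $M^0_\gamma$ is the centered moduli
space, of dimension $4|\gamma|-4$. The theorem thus describes forms of middle
degree on $M^0_\gamma$, with $t$ prescribing the action of $\ZZ$. The proof will
be completed in Section~\ref{S6}.

\section{Cluster charts}\label{S3}

Let $\gamma=\gamma_1+\dots+\gamma_n$, and let $y_j=(z_j,\tau_j)$ be points with
distinct $z_j$. Put
$$
 c_j(y)=\sum_{i\ne j}\frac{\gamma_i}{2}\lambda(y_j-y_i)\in\ft .
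$$
If $m_j\in M_{\gamma_j}$ have rational maps $\nu_j$ without common poles, let
$\Psi_y(m_1,\dots,m_n)$ be the monopole whose principal parts are those of the
maps $e^{-c_j}\nu_je^{c_j}$. We write $\Psi$ when $y_j$ is taken to be the
center of $m_j$. The map $\Psi$ commutes with translations and with $T$. Let
$P(r,\eta)$ be the set of tuples such that $x(m_j)$ lies within distance $r$ of
the center $y_j$, and $|z_i-z_j|\ge r/\eta$ for $i\ne j$.

\begin{theorem}\label{charts}
There are $r_0,\eta_0>0$ such that the following holds on $P(r,\eta)$, for
$r\ge r_0$ and $\eta\le\eta_0$.

(i) The position of $\Psi(m_1,\dots,m_n)$ is within distance $C$ of the union of
the $x(m_j)$.

(ii) The differential of $\Psi$ changes lengths by a factor $1+O(\eta^{1/4})$.

(iii) $\Psi$ is injective up to permutations of equal charges. Its image
contains every monopole whose position is a union of configurations of charges
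$\gamma_j$, of diameter $\le r/C$ and at horizontal distance $\ge Cr/\eta$ from
each other.
\end{theorem}

We prepare the proof with two lemmata. In both, $y$ satisfies
$|z_i-z_j|\ge r/\eta$, the poles of $m_j$ lie within $2r$ of $z_j$, and
$m=\Psi_y(m_1,\dots,m_n)$. We assume that \emph{one} of the two configurations
$x(m)$ and $\bigcup x(m_j)$ consists of parts of charge $\gamma_j$ within
distance $r$ of $y_j$.

Let $r'=r/\sqrt\eta$, and let $D_j$ be the disc of radius $4r'$ about $z_j$. The
formula $f_j(\sigma_je^{c_j})=\sigma$ defines an isomorphism from the complex
bundle of $m_j$ to that of $m$ over $D_j\times\RR$. It intertwines the operators
$\nabla_{\bar z}$ and $\nabla_\tau+\Phi$, and it extends across the poles by the
definition of $\Psi_y$. We let $f_j$ act on the adjoint bundles and put
$w_j=\log(|f_j|^2/\dim G)$, using the Hilbert--Schmidt norm. Since $f_j$
preserves the Killing form, $w_j\ge0$ also controls $f_j^{-1}$, and the distance
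from $f_j$ to the isometries is $O(\sqrt{w_j})$ when $w_j$ is small.

\begin{lemma}\label{compare}
We have $w_j\le C\sqrt\eta$ for $|\tau-\tau_j|\le4r'$, and the two
configurations are at distance at most $C$.
\end{lemma}

\begin{proof}
The Bogomolny equations imply that $w_j$ is subharmonic and that
\begin{equation}\label{bochner}
 \Delta|f_j|^2=2|\nabla f_j|^2+2|\ad(\Phi)f_j-f_j\ad(\Phi_j)|^2 .
\end{equation}
By Lemma~\ref{lines}, each configuration consists of parts of charge $\gamma_j$
that project within $3r$ of $z_j$. Let $H$ be the largest vertical distance from
a point of either configuration to the corresponding $y_j$. The bound for
$\nabla\lambda$ shows that, on $\partial D_j\times\RR$,
\begin{equation}\label{wall}
 |\psi_{x(m)}-\psi_{x(m_j)}-c_j|\le
 C\sqrt\eta\,\big(1+H/r+|\tau-\tau_j|/r'\big).
\end{equation}
By Lemma~\ref{lines}, the same bound holds there for $w_j$. On a horizontal disc
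$w_j$ is subharmonic up to curvature terms. So for large $|\tau|$ it exceeds its
maximum on the boundary circle by at most a constant. We compare $w_j$ with a
large multiple of the superharmonic function
$$
 \sqrt\eta\,\Big(H/r+\sqrt{1+(\tau-\tau_j)^2/r'^2}+16-|z-z_j|^2/r'^2\Big).
$$
It follows that the right hand side of \eqref{wall} bounds $w_j$ on all of
$D_j\times\RR$.

We claim that $H\le4r$. If not, one of $m$ and $m_j$, call it $m^\sharp$, has a
point of its position over $D_j$ at vertical distance $H$ from $y_j$. The other
one, $m^\flat$, has no such point at vertical distance more than $H/4$. Choose a
slab $D_j\times[\tau_-,\tau_+]$ that contains this point and lies at vertical
distance between $H/2$ and $2H$ from $y_j$. As the number of points is bounded,
we can arrange that no point of $x(m^\sharp)$ over $D_j$ has height within
$2\Lambda$ of $\tau_\pm$, where $\Lambda\ge cH$.

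The Higgs field of $m^\sharp$ defines a positive Borel subalgebra on the top of
the slab and a negative one on the bottom. Transport them along vertical lines.
If they were everywhere opposite, their intersection would extend the
$T_\CC$-bundle from the boundary of the slab to its interior. This is
impossible, because the enclosed charge is not zero. So on some vertical segment
there is a parallel section $v\ne0$ that lies in the positive nilradical at the
top and in the negative one at the bottom. It grows by a factor at least
$ce^{c\Lambda}$ as we move a distance $\Lambda$ inwards from either end. But
$m^\flat$ has no core near the slab. By Levinson's theorem, each of its parallel
sections is bounded on the segment by $C$ times the larger of its end values.
Transferring $v$ by $f_j^{\pm1}$, we find
$$
 cH\le C+\sup\nolimits_{\text{slab}}w_j\le C+CH/r,
$$
which is false if $r_0$ is large. This proves the claim and the bound for $w_j$.

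Now \eqref{bochner} and elliptic estimates show that $f_j$ carries $\Phi_j$
uniformly close to $\Phi$ for $|z-z_j|,|\tau-\tau_j|\le3r'$. This region
contains the cores over $D_j$ of both monopoles. Hence, by
Lemma~\ref{position}(i), the part of $x(m)$ over $D_j$ is a $C$-position of
$m_j$.
\end{proof}

\begin{lemma}\label{tangent}
Let the $m_j$ vary with velocities $a_j$, and let $y$ vary with speed at most
$C\sum\|a_j\|$. Then the velocity $a$ of $m$ satisfies
$\|a\|^2=(1+O(\eta^{1/4}))\sum\|a_j\|^2$.
\end{lemma}

\begin{proof}
Normalize $\|a\|^2+\sum\|a_j\|^2=1$. We identify a zero mode with the variation
it induces in the operator $\bar\partial=(\nabla_{\bar z},\nabla_\tau+\Phi)$.
With the usual normalization this preserves the pointwise norm, and
$\bar\partial^*a=0$. The section $u=\dot f_jf_j^{-1}$ satisfies
$$
 \bar\partial u=f_ja_j-a .
$$
Since $|\dot c_j|\le C\eta/r$, Lemmata~\ref{lines} and~\ref{compare} give
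$|u|\le C/r'$ where $2r'\le|z-z_j|\le4r'$ and $|\tau-\tau_j|\le4r'$. On the
horizontal discs with $2r'\le|\tau-\tau_j|\le3r'$, both the curvature and
$\nabla_{\bar z}u$ are $O(r'^{-2})$. On such a disc a compactly supported
section satisfies $\|v\|\le Cr'\|\nabla_{\bar z}v\|$, as one sees by integrating
by parts with the weight $\exp(C|z-z_j|^2/r'^2)$. So $u$ is $O(1/r')$ in mean
square on these discs as well.

Let $\chi$ be a cutoff equal to $1$ for $|z-z_j|,|\tau-\tau_j|\le2r'$ and
supported where both are $\le3r'$. Then
$\|u\,\nabla\chi\|\le Cr'^{-1/2}\le C\eta^{1/4}$. The identity
$\langle a,\bar\partial(\chi u)\rangle=0$ gives
$$
 \int\chi|a|^2=\int\chi\,\langle a,f_ja_j\rangle+O(\eta^{1/4}).
$$
In the same way,
$\int\chi|a_j|^2=\int\chi\langle a_j,f_j^{-1}a\rangle+O(\eta^{1/4})$. Since
$f_j$ is within $C\eta^{1/4}$ of an isometry, the two left hand sides differ by
$O(\eta^{1/4})$. By Lemma~\ref{decay}, the integrals of $|a|^2$ and $|a_j|^2$
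over the remaining regions are $O(1/r')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{charts}]
Parts (i) and (ii) follow from the two lemmata. Let $m$ be as in (iii), and let
$y^0_j$ be the barycenters of the parts of its position. Consider the maps
$\Psi_{(1-s)y^0+sy}$, $0\le s\le1$, where $y$ denotes the centers, on the tuples
with positions within $r$ of $y^0$. They are local diffeomorphisms, and by
Lemmata~\ref{compare} and~\ref{lines} the preimages of $m$ stay in a compact
subset of the interior of the domain. So the number of preimages does not depend
on $s$. For $s=0$ it is one, by factorization and Lemma~\ref{compare}.
Injectivity on all of $P(r,\eta)$ follows from this and (i), after enlarging $r$
and $\eta$ by constant factors.
\end{proof}

Dividing by translations, we obtain \emph{cluster charts} of $N_\gamma$, modeled
on
$$
 P_\bp=L_\bp\times N_{\gamma_1}\times\dots\times N_{\gamma_n},
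 \qquad L_\bp=\RR^{3n}/\RR^3 .
$$
Here $\bp$ denotes the partition $\gamma=\sum\gamma_j$, and $L_\bp$ is the space
of centers, which maps to $\oY$. By \eqref{Q},
$$
 \Psi^*d\Theta=\sum d\Theta_j+\sum_{i<j}d\arg R_{ij},\qquad
 R_{ij}=(z_i-z_j)^{(\gamma_i,\gamma_j)}(1+O(\eta)),
$$
where $R_{ij}$ collects the factors with one pole in each cluster. Thus a branch
of $\exp(it\sum\arg R_{ij})$ intertwines the operators $d_t$ on $N_\gamma$ and
on $P_\bp$. We always include this factor when transporting forms by $\Psi$.
Composing with rotations, we get charts in which the vertical direction is
replaced by any other one.

\begin{lemma}\label{rho}
$N_\gamma$ has bounded geometry. It carries a smooth $T$-invariant function
$\rho=|x|+O(1)$ with bounded gradient and Hessian, such that
$|\nabla\rho|\ge1/2$ outside a compact set.
\end{lemma}

\begin{proof}
Fix a small $\eta$. Every configuration splits into parts of diameter $\le r$ at
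distance $\ge Cr/\eta$ from each other, for some $r$ bounded in terms of $\eta$.
After a rotation the horizontal distances are comparable to the distances. So
each point has a neighborhood of definite size that is almost isometric to a
subset of $L_\bp\times(\text{a fixed compact set})$. Small balls therefore have
almost Euclidean volume. Since $N_\gamma$ is Ricci flat, Anderson's theorem
\cite{An} gives bounded geometry.

Let $g=|x|+O(1)$ be Lipschitz and $T$-invariant, and let $\rho$ be its image
under the heat flow at time $s$. By Theorem~\ref{charts}, a pointed limit at
infinity is a product $P_\bp$ with $n\ge2$. On it $g$, minus constants,
converges to a linear function on $L_\bp$ with unit gradient, plus a function
bounded by $C$. On a Ricci flat manifold, the heat flow of the second term has
gradient at most $C/\sqrt s$. It suffices to fix $s$ large.
\end{proof}

\section{Limit operators}\label{S4}

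{\bf Assumptions.}\ {\em From now on $t$ is fixed, and we argue by induction on
$|\gamma|$. We assume that Theorem~\ref{main} and all the results below hold for
smaller charges.}
\medskip

For an unordered partition $\bp$ of $\gamma$, let $S_\bp$ be the group that
permutes equal parts, and let $V_\bp=\bigotimes_j\cH_{\gamma_j}$. We put
$$
 \bH=\bigoplus_\bp
 L^2\big(L_\bp;\Lambda^*L_\bp^*\otimes V_\bp\big)^{S_\bp},
$$
with norms taken on $L_\bp/S_\bp$. The trivial partition is included and
contributes $\cH_\gamma$. The elements of $\bH$ are forms on the spaces $P_\bp$
that are harmonic along the fibers. Our limit operator is the flat operator
$D_0=d+d^*$ on $\bH$. Let $L_\bp^\circ\subset L_\bp$ be the set where the $z_j$
are distinct. A \emph{test section} is an element of $\bH$ whose non-trivial
components are smooth and compactly supported in the $L_\bp^\circ$. The
complement of $L_\bp^\circ$ has codimension two, so the test sections are dense
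in $H^1$. In particular, $D_0$ is essentially self-adjoint on them.

Suppose that $n\ge2$ and $V_\bp\ne0$. By Theorem~\ref{main} for the $\gamma_j$,
the numbers $t(\gamma_i,\gamma_j)$ are integers, even when $\gamma_i=\gamma_j$.
The factor $\exp(it\sum\arg R_{ij})$ is then single valued and
$S_\bp$-invariant. Given a test section $u$ on $L_\bp$ and $R$ large, let $u_R$
have the coefficients $R^{-\dim L_\bp/2}u(y/R)$ in an orthonormal frame. Let
$\chi_R$ cut off each factor $N_{\gamma_j}$ at $\rho\sim\delta R$, where
$\delta$ is so small that $\chi_Ru_R$ is supported in a cluster chart. We define
$$
 J_Ru=\Psi_*(\chi_Ru_R).
$$
On the summand $\cH_\gamma$ we let $J_R$ be the inclusion. For a smooth function
$g$ on $\oY$ with bounded gradient, Lemma~\ref{position}(ii) provides a
$T$-invariant function $g_R=g(x/R)+O(1/R)$ with gradient $O(1/R)$. Our cutoffs
will be of this kind.

\begin{lemma}\label{test}
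For test sections $u$ and $v$, as $R\to\infty$, we have
$\langle J_Ru,J_Rv\rangle\to\langle u,v\rangle$, and the forms
$$
 Rd_tJ_Ru-J_Rdu,\qquad *J_Ru-J_R{*u},\qquad g_RJ_Ru-J_R(gu)
$$
tend to zero in $L^2$, for suitable orientations of the $P_\bp$.
\end{lemma}

\begin{proof}
On the region where $\rho\le\sqrt R$ in every factor, Theorem~\ref{charts}
applies with $\eta=O(R^{-1/2})$. On the rest of the support, $\Psi$ is uniformly
bi-Lipschitz and $u_R$ has norm $o(1)$. The form $Rd\chi_R$ is bounded and
supported in this second region. Forms coming from different partitions
concentrate near disjoint compact subsets of $\oY$.
\end{proof}

\begin{definition}
Let $R=R_k\to\infty$. A sequence of forms $\psi_k$ has
\underline{finite energy} if $\|\psi_k\|+R\|D\psi_k\|$ is bounded. A bounded
sequence converges \underline{weakly} to $u\in\bH$ if
$\langle\psi_k,J_Rv\rangle\to\langle u,v\rangle$ for all test sections $v$. It
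converges \underline{strongly} if, in addition, $\|\psi_k\|\to\|u\|$.
\end{definition}

Every bounded sequence has a weakly convergent subsequence, and the norm is
weakly lower semicontinuous.

\begin{lemma}\label{closed}
If $\psi_k$ has finite energy and converges weakly to $u$, then $u\in H^1$, and
$Rd_t\psi_k$ and $Rd_t^*\psi_k$ converge weakly to $du$ and $d^*u$.
\end{lemma}

\begin{proof}
Pair $Rd_t^*\psi_k$ with $J_Rv$, and $Rd_t\psi_k$ with $*J_Rv$. After
integration by parts only $d_tJ_Rv$ appears. So Lemma~\ref{test} identifies the
weak limits as distributions on the $L_\bp^\circ$. Then $u\in H^1$ by essential
self-adjointness.
\end{proof}

\begin{theorem}\label{limit}
(i) There is $R_1$ such that $\|\psi\|\le5\|\rho D\psi\|$ for all $\psi$
compactly supported in $\{\rho\ge R_1\}$.

(ii) $\cH_\gamma$ is finite dimensional.

(iii) Every finite energy sequence supported in $\{\rho\le CR\}$ has a strongly
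convergent subsequence.
\end{theorem}

We shall use (iii), for smaller charges, in the following form. Given $\epsilon$
and $C$, there is a finite dimensional space $\mathcal T$ of test sections such
that
\begin{equation}\label{finite}
 \dist(\psi,J_R\mathcal T)^2\le\epsilon\big(\|\psi\|^2+R^2\|D\psi\|^2\big)
\end{equation}
for all large $R$ and all $\psi$ supported in $\{\rho\le CR\}$. Indeed, if this
failed for an increasing sequence of spaces $\mathcal T$ with dense union, we
would obtain a sequence violating (iii). The main step is the next lemma.

\begin{lemma}\label{annulus}
Statement (iii) holds for sequences supported in $\{cR\le\rho\le CR\}$.
\end{lemma}

\begin{proof}
We may assume that $\psi_k$ has a weak limit $u$, and that the images of the
measures $|\psi_k|^2$ under $x/R$ converge to a measure $\mu$ on
$\oY\smallsetminus0$. Regard $|u|^2$ as a measure on $\oY$. By Lemma~\ref{test},
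$|u|^2\le\mu$, and we have to prove equality. Let $\Sigma$ be the set of
configurations that have two distinct points on one vertical line.

Fix $x_0\notin\Sigma$, $x_0\ne0$, and let $\bp$ be its partition into coincident
points. Fix a small $\eta$. Let $g$ be supported so close to $x_0$ that, for
large $R$, the support of $g_R$ lies well inside a cluster chart with parameter
$\eta$. Transport $g_R\psi_k$ to a form $\varphi$ on $P_\bp$. We approximate
$\varphi$ in three steps.

First, let $\Pi$ be the spectral projection of the product Laplacian for the
interval $[0,\Lambda^2/R^2]$. Write $(1-\Pi)\varphi=\varphi'+d_t\xi$, with
$\varphi'$ coexact and $\|\xi\|\le(R/\Lambda)\|d_t\xi\|$. Then
$\|\varphi'\|\le(R/\Lambda)\|d_t\varphi\|=O(1/\Lambda)$. In the inner product of
$N_\gamma$, the pairing of $\varphi$ with $d_t\xi$ is $O(\|\xi\|/R)$, because
$g_R\psi_k$ has finite energy. The two inner products differ by
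$O(\eta^{1/4})$, so
$$
 \|d_t\xi\|^2=\langle\varphi,d_t\xi\rangle
 \le\big(O(1/\Lambda)+C\eta^{1/4}\|\varphi\|\big)\|d_t\xi\| .
$$
Cutting off $\Pi\varphi$, we obtain a sequence of finite energy \emph{for the
product metric}, supported in the chart, within
$O(1/\Lambda)+C\eta^{1/4}\|\varphi\|$ of $\varphi$.

Second, the product Laplacian is the sum of the Laplacians of the factors, and
commuting projections satisfy $1-\prod\Pi_j\le\sum(1-\Pi_j)$. Apply
\eqref{finite} in each $N_{\gamma_j}$, and Rellich's theorem in $L_\bp$. Our new
sequence is then as close as we wish to a fixed finite dimensional space of
tensor products of test forms, which we may take supported in the chart.

Third, such a tensor product is built from partitions $\bp_j$ of the $\gamma_j$.
Together they form a refinement $\bp'$ of $\bp$, with
$L_{\bp'}=L_\bp\times\prod L_{\bp_j}$. Its image in $N_\gamma$ is defined by the
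map $\Psi_\bp\circ\prod\Psi_{\bp_j}$, whereas $J_R$ uses $\Psi_{\bp'}$. These
two maps differ only in the normalizing elements $c_j$. By the bound for
$\nabla\lambda$, the difference is $O(\eta)$ and has gradient $O(1/R)$. The
action of $T_\CC$ is smooth, and the space $V_{\bp'}$ is fixed and finite
dimensional. Approximating its elements by compactly supported forms, we see
that the image of the tensor product is asymptotically within
$\omega(\eta)\|v\|$ of a form $J_Rv$. Here $\omega(\eta)\to0$ as $\eta\to0$,
independently of $v$.

Letting $\Lambda\to\infty$, we conclude that
$\|gu\|^2\ge(1-\omega'(\eta))\int g^2d\mu$, with $\omega'(\eta)\to0$. Since
$x_0$ and $\eta$ are arbitrary, $\mu=|u|^2$ outside $\Sigma$.

In particular, outside $\Sigma$ the measure $\mu$ is absolutely continuous with
respect to the sum of the Lebesgue measures of the $L_\bp$. We can apply this to
the rotated sequences. No configuration lies in all the rotates of $\Sigma$, so
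absolute continuity holds everywhere. But $\Sigma$ meets each $L_\bp$ in a null
set. Hence $\mu(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
(i) The non-trivial $L_\bp$ have dimension at least three, so Hardy's inequality
$\|v/|y|\|\le2\|D_0v\|$ holds on them. By duality,
$\|u\|\le2\||y|D_0u\|$ for compactly supported $u\in H^1$. Fix $A>1$. Arguing by
contradiction with Lemmata~\ref{closed} and~\ref{annulus}, we get
$\|\psi\|\le3\|\rho D\psi\|$ for $\psi$ supported in $\{R\le\rho\le AR\}$ and
$R$ large. Choose functions $\chi_i$ of $\log\rho$, supported in such shells,
with $\sum\chi_i^2=1$ and $\rho|\nabla\chi_i|\le C/\log A$. Then
$$
 \|\psi\|^2\le9\sum\|\rho D(\chi_i\psi)\|^2
 \le18\|\rho D\psi\|^2+C(\log A)^{-2}\|\psi\|^2 ,
$$
and we take $A$ large.

(ii) Applying (i) to cutoffs of $\psi\in\cH_\gamma$, we bound $\|\psi\|$ by its
norm on a fixed compact set. Elliptic regularity gives the claim.

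(iii) A subsequence converges on compact sets to some $\psi\in\cH_\gamma$. By
Lemma~\ref{annulus}, we may assume that it converges strongly on each shell
$\{\rho\ge\delta R\}$, the limits being the restrictions of one section $u$. By
(i), the norm of $\psi_k$ on $\{2A\le\rho\le\delta R\}$ is at most
$$
 C\big(\delta+\|\psi_k\|_{\{A\le\rho\le2A\}}
 +\|\psi_k\|_{\{\delta R\le\rho\le2\delta R\}}\big).
$$
The last two terms tend to norms of $\psi$ and $u$ on shells, and these vanish
as $A\to\infty$ and $\delta\to0$. So the sequence converges strongly to
$\psi+u$.
\end{proof}

\section{Spectral properties}\label{S5}

We begin with Hitchin's vanishing argument \cite{Hi}. Let
$\mathcal L_h=d_t\iota_{X_h}+\iota_{X_h}d_t$. This is the Lie derivative along
$X_h$, plus the constant $it(\gamma,h)$.

\begin{lemma}\label{middle}
The operators $\mathcal L_h$ vanish on $\cH_\gamma$. Moreover,
$\cH_\gamma=B_\gamma\oplus\vartheta\wedge B_\gamma$, where $B_\gamma$ consists
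of forms of degree $2|\gamma|-2$.
\end{lemma}

\begin{proof}
Since $X_h$ is bounded, the unitary group generated by $\mathcal L_h$ changes a
closed $L^2$ form by $d_t$ of an $L^2$ form. So it fixes the harmonic forms.

The K\"ahler forms, with their flat parts removed, descend to parallel forms
$\omega_i$ on $N_\gamma$. We have $\omega_3=d\iota_\xi\omega_2$ for a rotation
field $\xi$, and $\xi$ grows at most linearly by Lemma~\ref{position}. If
$\psi\in\cH_\gamma$, then $\omega_3\wedge\psi$ is harmonic and equals
$d_t(\iota_\xi\omega_2\wedge\psi)$. Integration by parts against a cutoff shows
that it vanishes. The same applies to $*\psi$. Write
$\psi=\psi_0+\vartheta\wedge\psi_1$ with $\iota_{X_\phi}\psi_i=0$. The $\psi_i$
are harmonic, and are killed by the transverse Lefschetz operator and by its
adjoint. So they have the middle transverse degree.
\end{proof}

Put $b_\gamma=\dim B_\gamma$. We now use the weight $e^{-2f}$, where
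$f=\rho^2/2R^2$. Let $\Delta_f$ be the Laplacian of $d_t$ in the weighted $L^2$
space. It is unitarily equivalent to the Witten Laplacian of $f$.

\begin{lemma}\label{confine}
There are $A,c>0$ such that, for large $R$, we have
$\Delta_f\ge c\rho^2/R^4$ on forms supported in $\{\rho\ge AR\}$.
\end{lemma}

\begin{proof}
Put $s=\rho/R^2$. By Lemma~\ref{rho}, the potential of the Witten Laplacian is
at least $s^2/8$ where $s$ exceeds a constant $s_1/2$.

Consider next a configuration $x_0$ with $|x_0|\ge AR$ and
$s=|x_0|/R^2\le s_1$. Let $O$ be the set of monopoles with position within
$\Lambda/s$ of $x_0$, for a large constant $\Lambda$. The unit sphere of $\oY$
is compact. So, if $A$ is large in terms of $\Lambda$, the set $O$ lies in one
of finitely many rotated cluster charts, with $n\ge2$ and clusters of size at
most $|x_0|/\Lambda$. On $O$ we then have
$$
 f=\text{const}+\langle e,y\rangle+O(1),\qquad e\in L_\bp,\quad|e|\ge cs,
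$$
where the $O(1)$ does not depend on $\Lambda$. On the product $P_\bp$, the
Witten Laplacian of a linear function $\langle e,y\rangle$ is the Laplacian plus
$|e|^2$. Hence every closed form has a primitive whose weighted norm is at most
$1/|e|$ times its own. Up to a constant, this property survives a bounded change
of the metric and of the weight. Extending the actual metric and weight from $O$
to $P_\bp$, we obtain $\Delta_f\ge cs^2$ on forms supported in $O$, with $c$
independent of $\Lambda$.

We patch these estimates with a quadratic partition of unity whose gradients are
$O(s/\Lambda)$. The error is $O(s^2/\Lambda^2)$, which is absorbed for large
$\Lambda$.
\end{proof}

In particular, $\Delta_f$ has discrete spectrum. Let $E_R$ be the span of its
eigenforms with eigenvalue at most $R^{-2}$. It is a finite dimensional
subcomplex that computes the weighted $L^2$ cohomology.

\begin{lemma}\label{cohomology}
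The cohomology of $E_R$ is the cohomology $H^*(N_\gamma;d_t)$ of all smooth
forms.
\end{lemma}

\begin{proof}
For large $a$, the flow of $\nabla\rho/|\nabla\rho|^2$ identifies
$\{\rho\ge a\}$ with $\{\rho=a\}\times[a,\infty)$. By Lemma~\ref{rho}, it
distorts the metric by at most $e^{C(s-s')}$ between the levels $s'<s$. The
homotopy operator that integrates from the level $a$ is thus dominated, in the
weighted norm, by the kernel $\exp(C(s-s')-(s^2-s'^2)/2R^2)$. It is bounded by
Schur's test. Forms pulled back from the level $a$ have finite weighted norm. So
both cohomologies equal that of the compact manifold $\{\rho\le a\}$.
\end{proof}

\begin{proposition}\label{small}
For large $R$, the graded space $E_R$ is isomorphic to
$\bigoplus_\bp V_\bp^{S_\bp}$, and the $\mathcal L_h$ vanish on it.
\end{proposition}

\begin{proof}
Give $\bH$ the weight $e^{-|y|^2}$. The corresponding Laplacian has spectrum in
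$\{0,2,4,\dots\}$. Its kernel $E_\infty=\bigoplus V_\bp^{S_\bp}$ consists of the
constant functions. On $\{\rho\le CR\}$, finite energy for $\Delta_f$ is
equivalent to finite energy for $D$. Lemma~\ref{confine} prevents mass from
escaping to $\rho/R=\infty$. So Lemma~\ref{closed} and Theorem~\ref{limit}(iii)
hold in the weighted spaces, with no condition on supports.

An orthonormal family in $E_R$ therefore subconverges strongly to an orthonormal
family in the spectral subspace for $[0,1]$, which is $E_\infty$. This bounds
the dimension of $E_R$ from above in each degree.

Conversely, let $u\in E_\infty$, and let $v$ be a test section such that
$\|v-u\|$ and $\|dv\|$ are less than $\epsilon$. The component of $J_Rv$
orthogonal to $E_R$ has the form $\varphi'+Rd_t\xi$, with $\varphi'$ and $\xi$
coexact. We have $\|\varphi'\|\le R\|d_tJ_Rv\|\le\epsilon+o(1)$. Also
$\|\xi\|\le R\|d_t\xi\|\le C$, so $\xi$ has finite energy. If $\xi_\infty$ is
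its limit along a subsequence, then
$$
 \lim\|Rd_t\xi\|^2=\lim\langle J_Rv,Rd_t\xi\rangle
 =\langle v-u,d\xi_\infty\rangle\le\epsilon\lim\|Rd_t\xi\| .
$$
Thus $J_Rv$ is asymptotically within $2\epsilon$ of $E_R$, which gives the lower
bound.

Finally, $\mathcal L_hJ_Rv=0$, by Lemma~\ref{middle} and the equivariance of
$\Psi$. A weight vector of $T$ in $E_R$ that is not killed by all $\mathcal L_h$
would be orthogonal to all test forms. This is impossible for large $R$, by
strong convergence.
\end{proof}

For a graded space $E$, let $P_E(\sq)$ be its Poincar\'e polynomial and put
$\chi'(E)=P_E'(-1)$. Here is our index formula.

\begin{theorem}\label{index}
We have
$$
 \sum_{\delta\mid\gamma}b_\delta=\chi'\big(H^*(N_\gamma;d_t)\big),
$$
where the sum is over the charges $\delta$ of which $\gamma$ is an integer
multiple.
\end{theorem}

\begin{proof}
Since $\vartheta$ is parallel and $X_\phi f=0$, the operators $\vartheta\wedge$
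and $\iota_{X_\phi}$ commute with $\Delta_f$. On $E_R$ they anticommute with
$d_t$, because $\mathcal L_\phi=0$. So $E_R=E'\oplus\vartheta\wedge E'$ as a
complex, where $E'=E_R\cap\ker\iota_{X_\phi}$. Consequently $\chi'(E_R)$ is the
Euler characteristic of $E'$, and it does not change when we pass to cohomology.
By Lemma~\ref{cohomology}, it equals the right hand side.

By Proposition~\ref{small}, $E_R$ is the part of charge $\gamma$ of the graded
symmetric algebra on $\bigoplus_\delta\cH_\delta$. By Lemma~\ref{middle},
$P_{E_R}(\sq)$ is then the coefficient of $Z^\gamma$ in
$$
 \prod_\delta\left(
 \frac{1+\sq^{2|\delta|-1}Z^\delta}{1-\sq^{2|\delta|-2}Z^\delta}
 \right)^{b_\delta}.
$$
At $\sq=-1$ each factor equals $1$ and has derivative
$b_\delta Z^\delta/(1-Z^\delta)$. This gives the left hand side.
\end{proof}

\section{Applications}\label{S6}

It remains to evaluate the topological side of Theorem~\ref{index}. Let
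$\Rat_k$ be the space of based rational functions of degree $k$, and twist its
de Rham complex by $is\,d\arg(\text{resultant})$. We use the result of Segal and
Selby \cite{SS} in the following form: the twisted cohomology vanishes unless
$ks\in\ZZ$, and in that case it is the cohomology of a circle, shifted by the
even integer $2(k-\gcd(k,ks))$.

\begin{lemma}\label{localize}
$\chi'(H^*(N_\gamma;d_t))$ equals $1$ if $\gamma=k\alpha^\vee$ for a positive
root $\alpha$ with $kt\ell_\alpha\in\ZZ$. It equals $0$ otherwise.
\end{lemma}

\begin{proof}
We may replace $N_\gamma$ by $\Rat_\gamma$. Choose a one-parameter subgroup
$\CC^*\subset T_\CC$ that acts on $Q$ with weight $l>0$. Then
$\Rat_\gamma=(\CC^*\times\mathcal Z)/\ZZ_l$, where $\mathcal Z=Q^{-1}(1)$. The
twisted cohomology vanishes unless $lt\in\ZZ$. In that case it is the product of
$H^*(\CC^*)$ and an isotypic component of $H^*(\mathcal Z)$ for $\ZZ_l$, and
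$\chi'$ is the Euler characteristic of this component.

Let $T'$ be the identity component of the kernel of the character
$(\gamma,\cdot)$ of $T$. It acts on the variety $\mathcal Z$ and commutes with
$\ZZ_l$. The Lefschetz number of an element of $\ZZ_l$ is the Euler
characteristic of its fixed set, so it is the same on $\mathcal Z$ and on
$\mathcal Z^{T'}$. Hence $\chi'$ does not change if we replace $\Rat_\gamma$ by
its $T'$-fixed subset.

A fixed $\nu$ takes values in the centralizer of $T'$ in $U^+$. This centralizer
is trivial unless $(\gamma,\cdot)$ is proportional to a positive root $\alpha$,
and then it is the root subgroup of $\alpha$. So the fixed set is empty unless
$\gamma=k\alpha^\vee$, in which case it is $\Rat_k$. On $\Rat_k$ the resultant
has weight $k\alpha$, while $Q$ has weight $k\ell_\alpha\alpha$. Since
$H^1(\Rat_k;\RR)$ has dimension one, the twist is $s=t\ell_\alpha$. The result
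of \cite{SS} now gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $b'_\delta=1$ if $\delta=p\alpha^\vee$, with $\alpha$ a positive root and
$t\ell_\alpha$ a rational number of denominator $p$. Let $b'_\delta=0$
otherwise. The coroots are primitive in the coroot lattice, and no two positive
ones are proportional. So $\sum_{\delta\mid\gamma}b'_\delta$ is the number found
in Lemma~\ref{localize}. By Theorem~\ref{index} and the inductive hypothesis,
$b_\gamma=b'_\gamma$. Lemma~\ref{middle} gives the degrees. This completes the
induction.
\end{proof}

Taking $t=0$, we obtain the statement conjectured by Montonen and Olive.

\begin{corollary}
The space $N_\gamma$ carries a non-zero $L^2$ harmonic form if, and only if,
$\gamma$ is a positive root of the Langlands dual group of $G$. In that case the
$L^2$ harmonic forms are spanned by one form of degree $2|\gamma|-2$ and its
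product with $\vartheta$.
\end{corollary}

\begin{example}
Let $G$ be of type $A_2$ and $t=0$. For $\gamma=\alpha_1^\vee+\alpha_2^\vee$,
the space $N_\gamma$ has the cohomology of a circle, while Proposition~\ref{small}
gives
$$
 P_{E_R}=(1+\sq)^2+b_\gamma\sq^2(1+\sq).
$$
So $b_\gamma=1$, and we recover the harmonic form on the Taub--NUT space. For
$\gamma=2\alpha_1^\vee+\alpha_2^\vee$ there is no $L^2$ harmonic form, although
each pair of distinct constituents binds.
\end{example}

\begin{example}
Let $G=E_8$ and let $\gamma$ be the highest coroot, which is a sum of $29$
simple coroots. The centered moduli space has dimension $112$. Up to a scalar,
it carries exactly one neutral $L^2$ harmonic form, of degree $56$.
\end{example}

\begin{thebibliography}{99}

\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under
Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of
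magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Bi1} R. Bielawski, \emph{Asymptotic metrics for $SU(N)$-monopoles with
maximal symmetry breaking}, Comm. Math. Phys. 199 (1998).

\bibitem{Bi2} R. Bielawski, \emph{Monopoles and clusters}, Comm. Math. Phys. 284
(2008).

\bibitem{BDF} A. Braverman, G. Dobrovolska, and M. Finkelberg,
\emph{Gaiotto--Witten superpotential and Whittaker D-modules on monopoles}, Adv.
Math. 300 (2016).

\bibitem{Ca} G. Carron, \emph{Th\'eor\`emes de l'indice sur les vari\'et\'es
non-compactes}, J. Reine Angew. Math. 541 (2001).

\bibitem{CNQ} C. Carvalho, V. Nistor, and Y. Qiao, \emph{Fredholm conditions on
non-compact manifolds: theory and examples}, arXiv:1703.07953.

\bibitem{Dod} J. Dodziuk, \emph{Eigenvalues of the Laplacian on forms}, Proc.
Amer. Math. Soc. 85 (1982).

\bibitem{Do} S. Donaldson, \emph{Nahm's equations and the classification of
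monopoles}, Comm. Math. Phys. 96 (1984).

\bibitem{DFHK} N. Dorey, C. Fraser, T. Hollowood, and M. Kneipp, \emph{S-duality
in $N=4$ supersymmetric gauge theories with arbitrary gauge group}, Phys. Lett.
B 383 (1996).

\bibitem{FKS} K. Fritzsch, C. Kottke, and M. Singer, \emph{Monopoles and the Sen
conjecture: Part I}, arXiv:1811.00601.

\bibitem{GL} J. Gauntlett and D. Lowe, \emph{Dyons and S-duality in $N=4$
supersymmetric gauge theory}, Nuclear Phys. B 472 (1996).

\bibitem{Gi} G. Gibbons, \emph{The Sen conjecture for fundamental monopoles of
distinct types}, Phys. Lett. B 382 (1996).

\bibitem{HHM} T. Hausel, E. Hunsicker, and R. Mazzeo, \emph{Hodge cohomology of
gravitational instantons}, Duke Math. J. 122 (2004).

\bibitem{Hi} N. Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients},
Comm. Math. Phys. 211 (2000).

\bibitem{Hu} J. Hurtubise, \emph{The classification of monopoles for the
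classical groups}, Comm. Math. Phys. 120 (1989).

\bibitem{Ja} S. Jarvis, \emph{Euclidean monopoles and rational maps}, and
\emph{Construction of Euclidean monopoles}, Proc. London Math. Soc. 77 (1998).

\bibitem{KR} C. Kottke and F. Rochon, \emph{$L^2$-cohomology of quasi-fibered
boundary metrics}, arXiv:2103.16655.

\bibitem{LN} R. Lauter and V. Nistor, \emph{Analysis of geometric operators on
open manifolds: a groupoid approach}, arXiv:math/0008130.

\bibitem{LWY} K. Lee, E. Weinberg, and P. Yi, \emph{Electromagnetic duality and
$SU(3)$ monopoles}, Phys. Lett. B 376 (1996).

\bibitem{Me} J. Mendizabal, \emph{A hyper-K\"ahler metric on the moduli spaces
of monopoles with arbitrary symmetry breaking}, arXiv:2306.03069.

\bibitem{MO} C. Montonen and D. Olive, \emph{Magnetic monopoles as gauge
particles?}, Phys. Lett. B 72 (1977).

\bibitem{MRV} G. Moore, A. Royston, and D. Van den Bleeken, \emph{Semiclassical
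framed BPS states}, J. High Energy Phys. (2016).

\bibitem{PR} M. Porrati and A. Rozenberg, \emph{Bound states at threshold in
supersymmetric quantum mechanics}, Nuclear Phys. B 515 (1998).

\bibitem{SS} G. Segal and A. Selby, \emph{The cohomology of the space of
magnetic monopoles}, Comm. Math. Phys. 177 (1996).

\bibitem{Sen} A. Sen, \emph{Dyon-monopole bound states, self-dual harmonic forms
on the multi-monopole moduli space, and $SL(2,\ZZ)$ invariance in string
theory}, Phys. Lett. B 329 (1994).

\bibitem{Ta1} C. Taubes, \emph{Stability in Yang--Mills theories}, Comm. Math.
Phys. 91 (1983).

\bibitem{Ta2} C. Taubes, \emph{Min-max theory for the Yang--Mills--Higgs
equations}, Comm. Math. Phys. 97 (1985).

\end{thebibliography}

\end{document}
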